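# Gaussian approximation of a squared norm and the lattice point problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a standardized sum of $n$ independent vectors in $\mathbb R^p$ with finite fourth moments. We study the error of the Gaussian approximation for $\|QX\|^2$. For i.i.d. summands and $p\ge5$ it is known to be $O(1/n)$. For $p=2,3,4$, the standard bound is still Esseen's $n^{-p/(p+1)}$ of 1945.

We prove that in every dimension the worst error over all distributions equals, up to one logarithm, the normalized worst remainder in the lattice point problem for ellipsoids. Esseen's exponents $2/3$, $3/4$, $4/5$ thereby improve to any exponents below $285/416$, $243/316$, $1$. The last value is optimal. For the root mean square error over the confidence level we obtain the exact order in all dimensions: $n^{-3/4}$ for $p=2$, $n^{-1}\sqrt{\log n}$ for $p=3$, and $n^{-1}$ for $p\ge4$. The upper bounds do not require identical distributions.

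The main tool is a structure theorem. After a polynomially small perturbation, the law of any such sum is close to a mixture of smooth laws on the translates of a single lattice.

*AMS Subject Classification:* Primary 60F05. Secondary 62E17, 11P21.

**Contents.** 1 Introduction. 2 Error bounds for quadratic forms. 3 Approximation by smooth lattice laws. 4 Proofs of the main results. A Properties of the lattice remainder. B Moments of a quadratic exponential sum. C Some bounds for weighted lattice sums.

## 1 Introduction

Let $\gamma$ be a standard normal vector in $\mathbb R^p$, let $Q$ be an invertible matrix, and define $z_\alpha$ by $\mathbb P(\|Q\gamma\|>z_\alpha)=\alpha$. These quantiles are routinely used for a non-Gaussian sum $X=\xi_1+\dots+\xi_n$ of independent centered vectors with $\operatorname{Var}(X)=I_p$. We measure the resulting error by
$$
\Delta_\infty=\sup_{0<\alpha<1}\bigl|\mathbb P(\|QX\|>z_\alpha)-\alpha\bigr|,\qquad
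\Delta_2^2=\int_0^1\bigl|\mathbb P(\|QX\|>z_\alpha)-\alpha\bigr|^2\,d\alpha .
$$

Spokoiny (2023) showed that the Gaussian deviation bounds of Laurent and Massart (2000) remain nearly valid for sub-gaussian sums, provided that the effective dimension is large and its square is small relative to $n$. For a fixed level $\alpha$, the case of a large dimension is by now well understood. Fang and Koike (2024) obtained $\Delta_\infty\to0$ for $p=o(n)$. Under moment and spectral conditions, Naumov, Samsonov, Spokoiny and Ulyanov (2026) proved the sharp bound $\Delta_\infty\lesssim\operatorname{tr}(B)/(n\|B\|)$, where $B=QQ^\top$. One of their conditions is $\operatorname{tr}(B^2)\ge6\|B\|^2$. For i.i.d. sums in a fixed dimension, the rate $1/n$ is due to Bentkus and Götze (1997) for $p\ge9$ and to Götze and Zaitsev (2014) for $p\ge5$.

All these sharp results need the dimension to be large enough. For $p=2,3,4$, the best general bound known to us is $n^{-p/(p+1)}$, proved by Esseen (1945). It is still the rate used by Fang, Liu and Shao (2023), and Götze and Zaitsev (2014) describe the precise rates in these dimensions as completely open.

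The difficulty is arithmetic. If the summands live on a lattice, then $\mathbb P(\|QX\|\le z)$ is a weighted number of lattice points in an ellipsoid. Esseen observed that bounds in the central limit theorem therefore imply bounds in the lattice point problem, which for $p=2$ includes the Gauss circle problem. Results on lattice points have in turn been applied to *lattice* distributions; see Yarnold (1972) and Assylbekov, Zubov and Ulyanov (2011). For a general distribution, the proofs of the $1/n$ rate reach lattice sums only after taking the modulus of the characteristic function of $\|QX\|^2$. This discards the cancellation on which the lattice point estimates in dimensions two and three depend.

This paper proves the converse of Esseen's implication: every bound in the lattice point problem for ellipsoids gives the matching bound for *all* distributions, up to a logarithm. The reason is that every sum of independent vectors is smooth along some lattice, even if its law has no visible lattice structure. We find this lattice by an entropy argument.

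**A motivating example. Regression with few parameters.** Consider the model $Y=\Psi\upsilon^*+\varepsilon$ with a full rank $n\times p$ design. The errors are independent and centered, with unit variance and fourth moments at most $\mathtt m_4$. They may be discrete and differently distributed. The least squares estimator satisfies
$$
\|\Psi(\tilde\upsilon-\upsilon^*)\|=\|X\|,\qquad X=(\Psi^\top\Psi)^{-1/2}\Psi^\top\varepsilon .
$$
Thus $\Delta_\infty$ and $\Delta_2$ are the coverage errors of the usual $\chi^2$ confidence ellipsoid. Our bounds depend on the errors and the design only through $\mathtt m_4\sum_ih_i^2$, where the $h_i$ are the leverages. For a balanced design this quantity is of order $1/n$. With two parameters, the coverage error is then $O(n^{-0.685})$ at every level and $O(n^{-3/4})$ on average over the levels. With four parameters it is $O(n^{-1+\epsilon})$ at every level.

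Section 2 states the results. Section 3 presents and proves the structure theorem, and Section 4 derives the results from it. Appendices A–C contain the required facts about lattice points.

## 2 Error bounds for quadratic forms

Throughout, $p\ge2$ and the following conditions hold.

**$(\boldsymbol\xi)$** *The vectors $\xi_1,\dots,\xi_n\in\mathbb R^p$ are independent and centered, their sum $X$ has $\operatorname{Var}(X)=I_p$, and*
$$
L\stackrel{\rm def}{=}\sum_{i=1}^n\mathbb E\|\xi_i\|^4\le\frac12 .
$$

**$(\boldsymbol Q)$** *The $p\times p$ matrix $Q$ satisfies $\|Q\|\,\|Q^{-1}\|\le\varkappa$.*

Unless stated otherwise, positive constants $C,c$ depend only on $p$ and $\varkappa$. The *i.i.d. case* means $\xi_i=n^{-1/2}\zeta_i$ with i.i.d. $\zeta_i$. Then $L=\mathbb E\|\zeta_1\|^4/n$.

### 2.1 The classical bounds

**Theorem 2.1** (Esseen, 1945; Götze and Zaitsev, 2014). *Consider the i.i.d. case with $\mathbb E\|\zeta_1\|^4\le\mathtt m_4$. If $Q=I_p$, then $\Delta_\infty\le C\mathtt m_4^{3/2}n^{-p/(p+1)}$. If $p\ge5$, then $\Delta_\infty\le C\mathtt m_4/n$ under $(Q)$.*

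This theorem is quoted for comparison and is not used below.

### 2.2 From lattice points to arbitrary distributions

For $r\ge1$ define the *lattice remainder*
$$
\mathcal R(r)=\sup_{\mathcal E}\bigl|\#(\mathbb Z^p\cap\mathcal E)-\operatorname{vol}(\mathcal E)\bigr| .
$$
The supremum is over closed ellipsoids with any center and orientation whose semi-axes are at most $r$ and whose axis ratio is at most $2$. Any larger bound on the axis ratio changes $\mathcal R$ by at most a constant factor; see Lemma A.1.

**Theorem 2.2.** *Under $(\xi)$ and $(Q)$,*
$$
\Delta_\infty\le C\,L^{p/2}\,\mathcal R(L^{-1/2})\,\log(1/L).
$$

The next result gives explicit rates.

**Theorem 2.3.** *Under $(\xi)$ and $(Q)$, for every $\epsilon>0$,*
$$
\Delta_\infty\le
\begin{cases}
C_\epsilon\,L^{285/416-\epsilon},&p=2,\\
C_\epsilon\,L^{243/316-\epsilon},&p=3,\\
C_\epsilon\,L^{1-\epsilon},&p=4,\\
C\,L,&p\ge5 .
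\end{cases}
$$

Here $285/416=0.685\ldots$ and $243/316=0.768\ldots$ After averaging over the level, the bounds become sharp in every dimension.

**Theorem 2.4.** *Under $(\xi)$ and $(Q)$,*
$$
\Delta_2\le
\begin{cases}
C\,L^{3/4},&p=2,\\
C\,L\sqrt{\log(1/L)},&p=3,\\
C\,L,&p\ge4 .
\end{cases}
$$

### 2.3 The worst case for i.i.d. sums

Let $\Delta^*_\infty(n)$ and $\Delta^*_2(n)$ be the suprema of $\Delta_\infty$ and $\Delta_2$ over all i.i.d. sums with $\mathbb E\|\zeta_1\|^4\le\mathtt m_4$ and all $Q$ satisfying $(Q)$.

**Theorem 2.5.** *Let $\varkappa\ge1$, and let $\mathtt m_4$ exceed a suitable constant depending on $p$. For all large $n$, with constants depending on $p,\varkappa,\mathtt m_4$,*
$$
c\,n^{-p/2}\,\mathcal R(\sqrt n)\le\Delta^*_\infty(n)\le C\,n^{-p/2}\,\mathcal R(\sqrt n)\log n . \tag{2.1}
$$
*Moreover, $\Delta_2^*(n)$ has the exact order $n^{-3/4}$ for $p=2$, $n^{-1}\sqrt{\log n}$ for $p=3$, and $n^{-1}$ for $p\ge4$. All the lower bounds are attained with $Q=I_p$ and bounded summands.*

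Let $\theta_p$ be the infimum of all $\theta\ge0$ such that every ellipsoid $\mathcal E$ with the origin in its interior satisfies
$$
\#(\mathbb Z^p\cap t\mathcal E)=t^p\operatorname{vol}(\mathcal E)+O_{\mathcal E}(t^\theta),\qquad t\to\infty . \tag{2.2}
$$
Combining (2.1) with Lemma A.1 identifies the best exponent.

**Corollary 2.6.** *The supremum of all $\lambda$ with $\Delta^*_\infty(n)=O(n^{-\lambda})$ equals $(p-\theta_p)/2$.*

### 2.4 Range of the results, open cases

The values $\theta_2$ and $\theta_3$ are unknown, and we do not determine them. Corollary 2.6 shows that nothing else is missing for the optimal exponent. For instance, the uniform rate $n^{-3/4+\epsilon}$ holds in the plane for all $\epsilon>0$ if and only if $\theta_2=1/2$. This is Hardy's conjecture for the circle, extended to all ellipses.

For $p=4$ the exponent $1$ is optimal, but the bound $O(1/n)$ itself is false; see Naumov et al. (2026). For $p\ge5$, Theorem 2.3 extends the Götze–Zaitsev bound to arbitrary independent summands. Naumov et al. (2026) ask about non-identically distributed summands when $\operatorname{tr}(B^2)=5\|B\|^2$, and Theorem 2.3 answers this for $p=5$. Our constants depend on $p$, so we make no claim about a growing dimension.

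## 3 Approximation by smooth lattice laws

For a lattice $\Lambda\subset\mathbb R^p$, write $|\Lambda|$ for its covolume and $\Lambda^*$ for its dual. Call $\Lambda$ *$K$-regular* if $\Lambda=A\mathbb Z^p$ with $\|A\|,\|A^{-1}\|\le K$. Then $\Lambda^*$ is $K$-regular as well.

Let $\phi$ be the density of $\gamma$, and let
$$
\psi=\phi-\frac16\sum_{i=1}^n\bigl\langle\nabla^3\phi,\mathbb E\,\xi_i^{\otimes3}\bigr\rangle
$$
be the one-term Edgeworth density. We write $\|\cdot\|_1$ for the $L^1$ norm and put
$$
\|w\|_{(k)}=\max_{0\le j\le k}\ \sup_x\,(1+\|x\|)^k\,\|\nabla^jw(x)\| .
$$

**Theorem 3.1.** *Fix integers $k,s\ge1$. There is $C=C(p,k,s)$ such that the following holds under $(\xi)$ whenever $\delta\stackrel{\rm def}{=}\sqrt L\le1/C$.*

*There exist a lattice $\Lambda$ such that $\delta^{-1}\Lambda$ is $C$-regular, a fundamental cell $\Pi$ of $\Lambda$, and functions $w_a\ge0$ on $\mathbb R^p$, $a\in\Pi$, with the following properties. If $a$ is uniform on $\Pi$ and $\gamma$ is independent of $X$, then for every Borel set $\mathcal A$*
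$$
\Bigl|\mathbb P(X+\delta^s\gamma\in\mathcal A)-\mathbb E_a\,|\Lambda|\sum_{y\in(a+\Lambda)\cap\mathcal A}w_a(y)\Bigr|\le CL . \tag{3.1}
$$
*Moreover,*
$$
\mathbb E_a\|w_a\|_{(k)}\le C, \tag{3.2}
$$
$$
\|\mathbb E_aw_a-\psi\|_1\le CL . \tag{3.3}
$$

The mesh of $\Lambda$ is of order $\delta$, while the weights $w_a$ vary on the scale $1$. The perturbation $\delta^s\gamma$ can be much smaller than the mesh, so it does not hide the lattice effects. In this section, constants depend on $p,k,s$, and $\delta$ is assumed small.

### 3.1 Smoothness of a convolution

Write $D_xf=f(\cdot-x)-f$. The first step of the next proof is the classical extraction of a Bernoulli component; see e.g. Mattner and Roos (2007).

**Lemma 3.2.** *Let $f_1,\dots,f_m$ be probability densities with $\|D_xf_l\|_1\le\epsilon$ for all $l$, where $0<\epsilon\le1$. Then $F_m=f_1*\dots*f_m$ satisfies*
$$
\|D_xF_m\|_1\le21\,\epsilon/\sqrt m .
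$$

*Proof.* Put $j=\lfloor1/\epsilon\rfloor\ge1/(2\epsilon)$ and $y=jx$. Then $\|D_yf_l\|_1\le1$, so $g_l=\min\{f_l,f_l(\cdot+y)\}$ has integral at least $1/2$. Let $b$ be the uniform law on $\{0,y\}$. Since $f_l\ge g_l*b$, we can write
$$
f_l=\tfrac12\,g_l'*b+\tfrac12\,g_l''
$$
with probability densities $g_l',g_l''$.

By unimodality of the binomial law, the total variation norm of $D_yb^{*i}$ is at most $2/\sqrt{i+1}$. Expand the convolution and let $Z\sim\operatorname{Bin}(m,1/2)$. As $\mathbb E(Z+1)^{-1}\le2/(m+1)$,
$$
\|D_yF_m\|_1\le2\,\mathbb E(Z+1)^{-1/2}\le3/\sqrt m .
$$

Let $u$ be the uniform law on $\{0,x,\dots,(j-1)x\}$. Then $\|f_m-f_m*u\|_1\le(j-1)\epsilon/2\le1/2$ and $D_x(F_m*u)=j^{-1}D_yF_m$. For $m\ge2$ this gives
$$
D_xF_m=j^{-1}D_yF_m+(D_xF_{m-1})*(f_m-f_m*u),
$$
and therefore
$$
\|D_xF_m\|_1\le6\epsilon/\sqrt m+\tfrac12\|D_xF_{m-1}\|_1 .
$$
The claim follows by induction, because $6+21/\sqrt2<21$. ∎

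### 3.2 Choice of the lattice

We first truncate the summands. Put
$$
\ell_i=\mathbb E\|\xi_i\|^4,\quad
\bar\xi_i=\xi_i\mathbb 1(\|\xi_i\|\le1),\quad
b_i=\mathbb E\bar\xi_i,\quad V_i=\operatorname{Var}(\bar\xi_i),\quad \bar X=\sum_i\bar\xi_i .
$$
Then $\mathbb P(\bar X\ne X)\le L$. The moments of $\bar\xi_i$ and $\xi_i$ of orders $1,2,3$ differ by at most $\ell_i$. In particular,
$$
\|b_i\|\le\ell_i,\qquad \operatorname{tr}V_i\le\sqrt{\ell_i}\le\delta,\qquad(1-2L)I_p\le\sum_iV_i\le I_p . \tag{3.4}
$$
By Rosenthal's inequality, every fixed moment of $\bar X$ is bounded by a constant. Set $J=2(k+p+1)$, so that $J\ge6$.

**Proposition 3.3.** *There are an index set $I_0$ with $\sum_{i\in I_0}\operatorname{tr}V_i\le1/4$ and vectors $v_1,\dots,v_p$ with the following properties. The matrix $\delta^{-1}(v_1,\dots,v_p)$ and its inverse have norms at most $C$. The density $f_0$ of $\sum_{i\in I_0}\bar\xi_i+\delta^s\gamma$ satisfies*
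$$
\|D_{v_{j_1}}\cdots D_{v_{j_l}}f_0\|_1\le C\delta^l\qquad\text{for all }l\le J\text{ and }j_1,\dots,j_l\le p . \tag{3.5}
$$

Bounding shifts by entropy increments is a known device for random walks; see Benjamini, Duminil-Copin, Kozma and Yadin (2015). Applied to the whole sum, it would lose a logarithmic factor. We apply it to partial sums of a well chosen size and return to the full scale by Lemma 3.2. Higher differences are handled by splitting the sum, as in Röllin and Ross (2015).

*Proof.* **Step 1. A scale with a small entropy increment.** Put $\eta^2=\delta^{2s+1}$. For an index set $I$, let $f_I$ be the density of $\sum_{i\in I}\bar\xi_i+\eta\gamma$, and let $h(I)$ be its differential entropy. Gaussian laws maximize entropy for a given covariance, so
$$
h(\{1,\dots,n\})-h(\emptyset)\le\tfrac p2\log(1+\eta^{-2})\le C\log(1/\delta). \tag{3.6}
$$

Let $\nu_i$ be the law of the difference of two independent copies of $\bar\xi_i$. For $i\notin I$, the increment $h(I\cup\{i\})-h(I)$ is the expected Kullback–Leibler divergence of $f_I(\cdot-\bar\xi_i)$ from $f_{I\cup\{i\}}$. Pinsker's inequality and the triangle inequality yield
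$$
\int\|D_xf_I\|_1^2\,\nu_i(dx)\le8\bigl\{h(I\cup\{i\})-h(I\setminus\{i\})\bigr\}. \tag{3.7}
$$
This also holds for $i\in I$, because convolution with a probability law does not increase $\|D_xf\|_1$.

Let the random set $I_q$ contain each index independently with probability $q$. Put $H(q)=\mathbb E\,h(I_q)$ and $\nu=\sum_i\nu_i$. Differentiating the polynomial $H$ and using (3.7), we get
$$
H'(q)=\sum_i\mathbb E\bigl\{h(I_q\cup\{i\})-h(I_q\setminus\{i\})\bigr\}\ge\frac18\int\mathbb E\|D_xf_{I_q}\|_1^2\,\nu(dx).
$$
Since $\int_\delta^{\sqrt\delta}dq/q=\frac12\log(1/\delta)$, bound (3.6) provides $q\in[\delta,\sqrt\delta]$ with $H'(q)\le C/q$. Fix this $q$ and put
$$
m=\lfloor1/q\rfloor,\qquad \omega(x)=\bigl(\mathbb E\|D_xf_{I_q}\|_1^2\bigr)^{1/2} .
$$
Together with (3.4), we obtain
$$
\int\omega^2d\nu\le Cm,\qquad\int\|x\|^4d\nu\le16\delta^2,\qquad\tfrac32I_p\le\int xx^\top d\nu\le2I_p . \tag{3.8}
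$$

**Step 2. A basis of good shifts.** For a constant $K_0$, define
$$
G=\bigl\{x:\ 0<\|x\|\le K_0\delta,\ \ \omega(x)\le K_0\sqrt m\,\|x\|\bigr\}.
$$
Outside $G$ we have $\|x\|^2\le K_0^{-2}\{\delta^{-2}\|x\|^4+\omega^2(x)/m\}$. By (3.8), we can fix $K_0$ so that $\int_{G^c}\|x\|^2d\nu\le1/2$. For every unit vector $u$, it follows that
$$
\int_G\langle u,x\rangle^2d\nu\ge1\ge\frac1{2p}\int_G\|x\|^2d\nu .
$$
Hence some $x\in G$ satisfies $\langle u,x\rangle^2\ge\|x\|^2/(2p)$. As $\omega(jx)\le j\omega(x)$ for positive integers $j$, we may replace $x$ by a multiple that lies in $G$ and has length at least $K_0\delta/2$.

Choose $v_1,\dots,v_p\in G$ in this way, each time with $u$ orthogonal to the vectors already chosen. Then $\|v_j\|\le C\delta$ and $|\det(v_1,\dots,v_p)|\ge c\delta^p$. This proves the claim about the matrix. We also have $\omega(v_j)\le K_0^2\sqrt m\,\delta$.

**Step 3. Return to the full scale.** Form $m$ disjoint random blocks of indices. Each index independently goes to each given block with probability $q$, and to none with probability $1-mq$. Every block has the law of $I_q$. So for some realization, the average of $\sum_j\|D_{v_j}f_I\|_1$ over the blocks $I$ is at most $pK_0^2\sqrt m\,\delta$. By Markov's inequality, at least $m/2$ blocks satisfy both
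$$
\max_j\|D_{v_j}f_I\|_1\le\epsilon\stackrel{\rm def}{=}4pK_0^2\sqrt m\,\delta
\qquad\text{and}\qquad\sum_{i\in I}\operatorname{tr}V_i\le\frac{4p}m .
$$
Here $\epsilon\le1$, because $m\le1/\delta$.

From these blocks form $J$ disjoint groups of $m'=\lfloor m/(16pJ)\rfloor$ blocks each. Since $m\ge\delta^{-1/2}/2$ is large, $m'\ge cm$. Let $I_0$ be the union of all the groups. Then $\sum_{i\in I_0}\operatorname{tr}V_i\le1/4$.

By Lemma 3.2, the convolution $g$ of the densities $f_I$ within one group satisfies $\|D_{v_j}g\|_1\le21\epsilon/\sqrt{m'}\le C\delta$. As $Jm'\eta^2\le\delta^{2s}$, the density $f_0$ is the convolution of the $J$ group densities and a centered Gaussian law. Letting each difference operator act on a separate group gives (3.5). ∎

### 3.3 Proof of Theorem 3.1

Let $\Lambda$ be generated by $v_1,\dots,v_p$, and let $\Pi=\{\sum_jt_jv_j:-\frac12\le t_j<\frac12\}$. Let $S$ be the density of a sum of $J+2$ independent vectors uniform on $\Pi$. In the coordinates $t_j$, this is a product of B-splines. It is even, belongs to $C^J$, and satisfies $|\Lambda|\sum_{z\in\Lambda}S(z)=1$. The derivative of a B-spline is a first difference of the B-spline of the previous order. Hence, for $l\le J$,
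$$
\partial_{v_{j_1}}\cdots\partial_{v_{j_l}}S=\pm D_{v_{j_1}}\cdots D_{v_{j_l}}\tilde S \tag{3.9}
$$
with a probability density $\tilde S$ depending on $j_1,\dots,j_l$.

Let $f$ be the density of $\bar X+\delta^s\gamma$. It inherits (3.5) from $f_0$. Define
$$
w_a(x)=|\Lambda|\sum_{y\in a+\Lambda}f(y)\,S(x-y),\qquad\text{so that}\qquad\mathbb E_aw_a=f*S .
$$

**Proof of (3.1).** Let $\pi$ be the symmetric probability law with mass $|\Lambda|S(z)$ at $z\in\Lambda$. On $a+\Lambda$ we have $w_a=f*\pi$. The second term in (3.1) therefore equals $\int_{\mathcal A}f*\pi$. By symmetry of $\pi$,
$$
\|f*\pi-f\|_1\le\tfrac12\int\|D_zD_zf\|_1\,\pi(dz)\le C\delta^2 .
$$
The last step uses (3.5), since each such $D_z$ is a sum of at most $C$ translates of the operators $\pm D_{v_j}$. It remains to recall that $\mathbb P(\bar X\ne X)\le L$.

**Proof of (3.2).** By (3.9) and summation by parts,
$$
\mathbb E_a\|\partial_{v_{j_1}}\cdots\partial_{v_{j_l}}w_a\|_1\le\|D_{v_{j_1}}\cdots D_{v_{j_l}}f\|_1\le C\delta^l .
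$$
Each coordinate derivative is a combination of the $\partial_{v_j}$ with coefficients $O(1/\delta)$. The same argument applies to $f_0*S$. In terms of Sobolev norms,
$$
\mathbb E_a\|w_a\|_{W^{J,1}}\le C,\qquad\|f_0*S\|_{W^{J,1}}\le C . \tag{3.10}
$$
On a unit cube, the Sobolev embedding and interpolation inequalities give
$$
\|w\|_{C^k}^2\le C\|w\|_{W^{J/2,1}}^2\le C\|w\|_{L^1}\|w\|_{W^{J,1}} .
$$
Consequently,
$$
\|w_a\|_{(k)}^2\le C\|w_a\|_{W^{J,1}}\int(1+\|x\|)^{2k}w_a(x)\,dx .
$$
The expectation of the last integral is bounded by the moment bounds for $\bar X$. The Cauchy–Schwarz inequality now gives (3.2).

**Proof of (3.3).** Number the summands so that $I_0=\{1,\dots,n_0\}$. Let $\mu_i$ be the law of $\bar\xi_i$, and put $g_i=\mathcal N(b_i,V_i)$ and $d_i=\mu_i-g_i$. With products meaning convolutions, telescoping twice gives Bergström's identity
$$
\prod_i\mu_i=\prod_ig_i+\sum_id_i\prod_{l\ne i}g_l+\sum_{j<i}d_i\,d_j\prod_{l<j}\mu_l\prod_{l>j,\,l\ne i}g_l . \tag{3.11}
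$$
Convolving the left side with $\lambda=S*\mathcal N(0,\delta^{2s}I_p)$ gives $f*S$.

The moments of $d_i$ up to order two vanish. Its absolute moments of orders three and four are $O(\tau_i)$ and $O(\ell_i)$, where $\tau_i=\mathbb E\|\xi_i\|^3$. Also $\sum_i\tau_i\le\sqrt{pL}$.

In the double sum, consider the density
$$
u_{ij}=\lambda\prod_{l<j}\mu_l\prod_{l>j,\,l\ne i}g_l .
$$
If $j>n_0$, it has the convolution factor $f_0*S$. If $j\le n_0$, it has a Gaussian factor with covariance at least $(1-2L-\frac14-\delta)I_p\ge\frac12I_p$. In both cases $\|\nabla^6u_{ij}\|_1\le C$, in the first one by (3.10). Two applications of Taylor's formula give $\|d_i\,d_j\,u_{ij}\|_1\le C\tau_i\tau_j$. So the double sum contributes $O(L)$.

By (3.4), the density of $\prod_ig_i$ is $\phi+O(L)$ in $L^1$, and the density $\phi_i$ of $\prod_{l\ne i}g_l$ satisfies $\|\nabla^3(\phi_i-\phi)\|_1\le C\delta$. The third moment tensor of $d_i$ is $\mathbb E\,\xi_i^{\otimes3}+O(\ell_i)$. Taylor's formula gives, in $L^1$,
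$$
d_i*\phi_i=-\tfrac16\langle\nabla^3\phi,\mathbb E\,\xi_i^{\otimes3}\rangle+O(\ell_i+\delta\tau_i).
$$
Thus the first two terms of (3.11) add up to $\psi+O(L)$. Finally, $\lambda$ is centered with second moment $O(\delta^2)$, so $\|\psi*\lambda-\psi\|_1\le CL$. ∎

## 4 Proofs of the main results

Let $\mathbb B_r$ be the closed centered ball of radius $r$. Fix a smooth function $0\le\chi\le1$ that equals $1$ on $\mathbb B_2$ and vanishes outside $\mathbb B_3$. Fix also a sufficiently large integer $k_0=k_0(p)>2p$.

### 4.1 Reduction to weighted lattice sums

For a translated lattice $a+\Lambda$, define the error functional
$$
\sigma(g)=|\Lambda|\sum_{y\in a+\Lambda}g(y)-\int g(x)\,dx .
$$
For $R\ge1$ and $q\in\{2,\infty\}$, let $\mathcal W_q(R)$ be the supremum of the $L^q([R,2R],dr/R)$ norms of the functions
$$
r\mapsto\sigma\bigl(W(\cdot/R)\,\mathbb 1_{\mathbb B_r}\bigr).
$$
The supremum is over $K$-regular lattices, all shifts $a$, and real functions $W$ on $\mathbb R^p$ with $\|W\|_{C^{k_0}}\le1$. Here $K$ is a sufficiently large constant depending on $p$ and $\varkappa$.

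**Proposition 4.1.** *Suppose that $\mathcal W_q\le\mathcal H$, where $\mathcal H$ is nondecreasing and*
$$
\mathcal H(R)\ge cR^{p-2},\qquad \mathcal H(\tau R)\le C\tau^{p+1}\mathcal H(R)\qquad(\tau,R\ge1).
$$
*Then $\Delta_q\le C\,L^{p/2}\,\mathcal H(L^{-1/2})$.*

*Proof.* We may assume that $\|Q\|=1$ and that $L$ is small. Put $N=L^{-1/2}$ and $k=k_0+p+2$. Let $F$, $\tilde F$, $\Phi$ be the distribution functions of $\|QX\|$, $\|Q(X+N^{-3}\gamma)\|$, $\|Q\gamma\|$. Then
$$
\Delta_\infty=\sup|F-\Phi|,\qquad\Delta_2^2=\int(F-\Phi)^2\,d\Phi .
$$
Since $\Phi'\le C$ and $\mathbb P(N^{-3}\|\gamma\|>L)\le pL$,
$$
|F-\Phi|(t)\le CL+\sum_\pm|\tilde F-\Phi|(t\pm L). \tag{4.1}
$$

The function $\psi-\phi$ is odd, so $\Phi(t)=\int_{\|Qx\|\le t}\psi$. Apply (3.1) and (3.3) with $s=3$, and substitute $z=NQx$. This gives
$$
|\tilde F-\Phi|(t)\le CL+N^{-p}\,\mathbb E_a\bigl|\sigma\bigl(u_a(\cdot/N)\mathbb 1_{\mathbb B_{Nt}}\bigr)\bigr| . \tag{4.2}
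$$
Here $\sigma$ refers to $NQ(a+\Lambda)$, which is a translate of a $K$-regular lattice, and $u_a=|\det Q|^{-1}w_a\circ Q^{-1}$. By (3.2), $\mathbb E_a\|u_a\|_{(k)}\le C$.

Fix $u$ with $\|u\|_{(k)}\le1$ and put $E(r)=\sigma(u(\cdot/N)\mathbb 1_{\mathbb B_r})$. For $r\le1$, we have $|E(r)|\le C$. Now let $r\in[R,2R]$ with $R=2^j\ge1$, and put $\tau=R/N$.

If $\tau\le1$, take $W=u(\tau\,\cdot)$. The normalized $L^q$ norm of $E$ on $[R,2R]$ is then at most $C\mathcal H(N)$.

If $\tau>1$, write $u(z/N)=g(z)+W(z/R)$, where
$$
g(z)=u(z/N)\chi(3z/R),\qquad W(x)=u(\tau x)\{1-\chi(3x)\}.
$$
The function $g$ is supported in $\mathbb B_R$ and has $\|\nabla^{p+1}g\|_1\le C$. Poisson summation gives $|\sigma(g)|\le C$. Further, $\|W\|_{C^{k_0}}\le C\tau^{-p-2}$, so the normalized norm of the second part is at most $C\tau^{-1}\mathcal H(N)$.

Thus $|E|\le C+E_1$, where $E_1$ vanishes for $r<1$ and has normalized norm at most $C\min(1,\tau^{-1})\mathcal H(N)$ on each $[R,2R]$. For $q=\infty$, this gives $|E|\le C\mathcal H(N)$. For $q=2$, the bound $\Phi'\le C$ yields
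$$
\int E^2\bigl(N(t\pm L)\bigr)\,d\Phi(t)\le C+C\,\mathcal H^2(N)\sum_R\tau\min(1,\tau^{-2})\le C\,\mathcal H^2(N).
$$
Insert these bounds into (4.1) and (4.2), using Minkowski's inequality for the average over $a$. The term $CL$ is absorbed because $\mathcal H(N)\ge cN^{p-2}$. ∎

### 4.2 Proofs of Theorems 2.2, 2.3 and 2.4

Proposition C.1 provides majorants for $\mathcal W_\infty$ and $\mathcal W_2$. They satisfy the conditions of Proposition 4.1; for the majorant in (C.1), this follows from Lemma A.1. So (C.1) proves Theorem 2.2, (C.3) proves Theorem 2.4, and (C.2) proves Theorem 2.3 for $p\ge4$.

For $p=2,3$ we use two published results. They concern any compact convex body with the origin in its interior and a smooth boundary of positive Gaussian curvature. For such a body, (2.2) holds

- for every $\theta>131/208$ if $p=2$ (Huxley, 2003);
- for every $\theta>231/158$ if $p=3$ (Guo, 2012).

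By Lemma A.1(iii), $\mathcal R(r)\le C_\theta r^\theta$ for these $\theta$. Theorem 2.2 gives $\Delta_\infty\le C_\theta L^{(p-\theta)/2}\log(1/L)$, which is the claim. ∎

### 4.3 Proof of Theorem 2.5

The upper bounds follow from Theorems 2.2 and 2.4, since $1/n\le L\le\mathtt m_4/n$. The lower bounds follow Esseen's idea, with a small drift that moves the center of the ellipsoid. Take $Q=I_p$.

**Construction.** Up to an integer shift, an ellipsoid in the definition of $\mathcal R(\sqrt n)$ has the form
$$
\mathcal E=\{x:\|A(x-b)\|\le r\},\qquad I_p\le A\le2I_p,\quad b\in[0,1]^p,\quad r\le\sqrt n .
$$
The convex cone generated by the matrices $zz^\top$, $z\in\mathbb Z^p$, is dense in the positive semidefinite cone. Hence it contains all positive definite matrices. By compactness, there is a finite set $\mathcal Z\subset\mathbb Z^p\setminus\{0\}$ such that every $M$ with $I_p/8\le M\le2I_p$ can be written as
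$$
M=\sum_{z\in\mathcal Z}\lambda_zzz^\top,\qquad\lambda_z\ge0 .
$$
Taking traces shows that $\sum_z\lambda_z\le2p$.

Use this with $c_0=1/(5p)$ and $M=A^{-2}-I_p/8+bb^\top/(c_0n^2)$. Let $Y$ have mass $c_0\lambda_z/2$ at each of $\pm z$, additional mass $c_0/16\pm b_j/(2n)$ at the coordinate vectors $\pm\mathbf e_j$, and the remaining mass at zero. Then $Y$ is bounded, its third moments are $O(1/n)$, and
$$
\mathbb EY=b/n,\qquad\operatorname{Var}(Y)=c_0A^{-2}.
$$
Take $\zeta_i=c_0^{-1/2}A(Y_i-b/n)$, where the $Y_i$ are independent copies of $Y$.

**A local limit estimate.** The masses of $Y$ at $0$ and at each $\mathbf e_j$ are bounded below. So the characteristic function $\varphi$ of $Y-b/n$ satisfies, on $[-\pi,\pi]^p$,
$$
|\varphi(t)|\le e^{-c\|t\|^2},\qquad\bigl|\varphi(t)-e^{-c_0\|A^{-1}t\|^2/2}\bigr|\le C\bigl(\|t\|^3/n+\|t\|^4\bigr).
$$
Fourier inversion gives, uniformly in $y\in\mathbb Z^p$, $A$ and $b$,
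$$
\mathbb P\Bigl(\sum_iY_i=y\Bigr)=\frac{\det A}{(2\pi c_0n)^{p/2}}\exp\Bigl\{-\frac{\|A(y-b)\|^2}{2c_0n}\Bigr\}+O(n^{-p/2-1}).
$$
Divide by the leading term and sum over $y\in\mathcal E$. With $t=r/\sqrt{c_0n}\le C$, we obtain
$$
\#(\mathbb Z^p\cap\mathcal E)-\operatorname{vol}(\mathcal E)=\frac{(2\pi c_0n)^{p/2}}{\det A}\int_{[0,t]}e^{u^2/2}\,d(F-\Phi)(u)+O(n^{p/2-1}).
$$
Integration by parts yields
$$
\bigl|\#(\mathbb Z^p\cap\mathcal E)-\operatorname{vol}(\mathcal E)\bigr|\le Cn^{p/2}\Bigl\{|F-\Phi|(t)+\int_0^tu\,|F-\Phi|(u)\,du+\frac1n\Bigr\}. \tag{4.3}
$$

**The lower bounds.** For $A=I_p$ and $b=0$, the function $F$ is constant between consecutive points $\sqrt{j/(c_0n)}$. On each such interval within $[1/2,1]$, the function $\Phi$ increases by at least $c/n$. Hence
$$
\Delta^*_\infty(n)\ge\Delta_2^*(n)\ge c/n .
$$
This settles $\Delta_2^*$ for $p\ge4$. It also absorbs the term $1/n$ in (4.3). Taking the supremum over $\mathcal E$ proves the lower bound in (2.1).

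For $p=2,3$, keep $A=I_p$ and $b=0$, and put $P(r)=\#(\mathbb Z^p\cap\mathbb B_r)-\operatorname{vol}(\mathbb B_r)$. On $[0,1]$ we have $\Phi'(u)\ge cu^{p-1}$. By (4.3) and the Cauchy–Schwarz inequality,
$$
\int_{1/2}^1P^2(\sqrt{c_0n}\,t)\,dt\le Cn^p\,(\Delta_2^2+n^{-2}).
$$
The classical mean square theorems state that $\int_0^xP^2(\sqrt u)\,du$ is asymptotic to a positive multiple of $x^{3/2}$ for $p=2$ (Cramér, 1922) and of $x^2\log x$ for $p=3$ (Jarník, 1940). So the left side is of order $\sqrt n$ and $n\log n$, respectively. This gives $\Delta_2\ge cn^{-3/4}$ for $p=2$ and $\Delta_2\ge cn^{-1}\sqrt{\log n}$ for $p=3$. ∎

## A Properties of the lattice remainder

Part (iii) below shows that the quoted lattice point estimates are automatically uniform in the shape and the center of the ellipsoid.

**Lemma A.1.** *Let $r,\tau\ge1$.*

(i) *Every ellipsoid $\mathcal E$ with semi-axes at most $\tau r$ and axis ratio at most $K$ satisfies $|\#(\mathbb Z^p\cap\mathcal E)-\operatorname{vol}(\mathcal E)|\le C_K\tau^p\,\mathcal R(r)$.*

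(ii) *$\mathcal R(r)\ge cr^{p-2}$.*

(iii) *If (2.2) holds with some $\theta\ge0$ for every ellipsoid with the origin in its interior, then $\mathcal R(r)\le C_\theta r^\theta$.*

*Proof.* If $M$ is a nonsingular integer matrix, then $\mathbb Z^p$ is a union of $|\det M|$ cosets of $M\mathbb Z^p$. Hence the remainder of $\mathcal E$ is a sum of the remainders of $|\det M|$ translates of $M^{-1}\mathcal E$.

(i) Write $\mathcal E=x+tA\mathbb B_1$ with $\|A\|=1$, $\|A^{-1}\|\le K$ and $t\le\tau r$. Obtain $M$ by rounding the entries of $\lambda A$, where $\lambda=3pK\tau$. The singular values of $A^{-1}M$ lie in $[5\lambda/6,7\lambda/6]$. So $M^{-1}\mathcal E$ is admissible for $\mathcal R(r)$, and $|\det M|\le(2\lambda)^p$.

(ii) The ball $\mathbb B_r$ contains at least $cr^p$ nonzero integer points, and they lie on at most $r^2$ centered spheres. The counting function therefore has a jump of size at least $cr^{p-2}$.

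(iii) Parametrize the ellipsoids $\mathcal E=x+A\mathbb B_1$ by the open set of pairs $(A,x)$ with $A$ invertible and $\|A^{-1}x\|<1$. Let $\mathcal F_j$ consist of the pairs for which the absolute remainder of $t\mathcal E$ is at most $jt^\theta$ for all $t>1$. These sets cover the parameter space. They are closed in it, because $\mathcal E_l\to\mathcal E$ implies $(1-\epsilon)\mathcal E_l\subset\mathcal E\subset(1+\epsilon)\mathcal E_l$ for every $\epsilon\in(0,1)$ and all large $l$.

By Baire's theorem, some $\mathcal F_j$ contains a product $U\times V$ of nonempty bounded open sets. For large $t$, the set $tV$ contains a unit cube. By periodicity, the remainder of $x+tA\mathbb B_1$ is then at most $C(1+t)^\theta$ for all $A\in U$, all $x\in\mathbb R^p$ and all $t>0$.

Fix $A_0\in U$. For any $A$ with $\|A\|=1$ and $\|A^{-1}\|\le2$, obtain $M$ by rounding $\lambda AA_0^{-1}$. If $\lambda$ is a large constant, then $\lambda M^{-1}A\in U$ and $|\det M|\le C$. The coset decomposition completes the proof. ∎

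## B Moments of a quadratic exponential sum

In the last two appendices, $e(x)=e^{2\pi ix}$ and $\hat g(m)=\int g(x)e(-\langle m,x\rangle)\,dx$. Constants may depend on $K$ and on the exponent $\beta$ below. The method of this appendix is due to Götze (2004) and to Buterus, Götze, Hille and Margulis (2022). It was also used by Götze and Zaitsev (2014). We need a version with smooth weights.

For a unimodular lattice $\Gamma\subset\mathbb R^p\times\mathbb R^p$, let $\operatorname{ht}(\Gamma)\ge1$ be the largest reciprocal covolume of a nonzero subgroup of $\Gamma$ in its linear span. By Minkowski's theory of successive minima, a centered ball of radius $t\ge1$ contains at most $Ct^{2p}\operatorname{ht}(\Gamma)$ points of $\Gamma$. Also, $\operatorname{ht}(\Gamma)\le C$ if all nonzero vectors of $\Gamma$ have length at least $c$.

The group $\mathrm{SL}_2(\mathbb R)$ acts linearly on pairs of vectors. Let $\mathsf k_\varphi$ be the rotation by the angle $\varphi$, and put
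$$
\mathsf d_R=\begin{pmatrix}R&0\\0&1/R\end{pmatrix},\qquad\mathsf u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix}.
$$

**Theorem B.1** (Buterus et al., 2022, Theorem 5.12). *If $\beta p>2$, then for every $g\in\mathrm{SL}_2(\mathbb R)$ and every such $\Gamma$,*
$$
\int_0^{2\pi}\operatorname{ht}(g\,\mathsf k_\varphi\Gamma)^\beta\,d\varphi\le C_{p,\beta}\operatorname{ht}(\Gamma)^\beta\,\|g\|^{\beta p-2}.
$$

For $|s|\le2$, the matrix $\mathsf u_s$ is the product of a bounded lower triangular matrix and the rotation by $-\arctan s$. Conjugation by $\mathsf d_R$ keeps the triangular factor bounded when $R\ge c$. Therefore
$$
\int_{-2}^2\operatorname{ht}(\mathsf d_R\mathsf u_s\Gamma)^\beta\,ds\le C\operatorname{ht}(\Gamma)^\beta R^{\beta p-2},\qquad R\ge c. \tag{B.1}
$$

**Lemma B.2.** *Let $\Lambda$ be $K$-regular, let $R\ge1$, and let $W$ be a real function supported in $\mathbb B_3$ with $\|W\|_{C^{k_0}}\le C$. Put*
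$$
\Theta(t)=|\Lambda|\sum_{y\in a+\Lambda}W(y/R)\,e(t\|y\|^2),\qquad\vartheta(t)=1+R^{-p}|\Theta(t)|^2 .
$$
*If $\beta p>2$ and $c/R\le T\le1$ for a fixed $c>0$, then*
$$
\int_{-1}^1\vartheta^\beta\,dt\le CR^{\beta p-2},\qquad\frac1T\int_{T/2\le|t|\le T}\vartheta^\beta\,dt\le C(RT)^{\beta p-2}. \tag{B.2}
$$

*Proof.* Expand $|\Theta|^2$ as a sum over pairs $y$, $y+z$, and apply Poisson summation in $y$. With $\Gamma=\Lambda^*\times\Lambda$, and since $k_0>2p$,
$$
\vartheta(t)\le C\sum_{z\in\Lambda\cap\mathbb B_{6R}}\ \sum_{m\in\Lambda^*}\bigl(1+R\|m+2tz\|\bigr)^{-k_0}\le C\operatorname{ht}(\mathsf d_R\mathsf u_{2t}\Gamma).
$$
The first bound in (B.2) now follows from (B.1).

For the second bound, cover the range of integration by $O(1/T)$ intervals $|t-t_0|\le T^2$ with $T/2\le|t_0|\le T$. If $2t=2t_0+T^2s$, then $\mathsf d_R\mathsf u_{2t}\Gamma=\mathsf d_{RT}\mathsf u_s\Gamma'$, where
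$$
\Gamma'=\bigl\{\bigl((m+2t_0z)/T,\ Tz\bigr):m\in\Lambda^*,\ z\in\Lambda\bigr\}.
$$
The nonzero vectors of $\Gamma'$ have length at least $c$. For $m=0$ this follows from $2|t_0|\ge T$. For $m\ne0$, either $\|m+2t_0z\|\ge\|m\|/2$ or $T\|z\|\ge\|m\|/4$. So $\operatorname{ht}(\Gamma')\le C$, and by (B.1) each interval contributes at most $CT^2(RT)^{\beta p-2}$ to the integral. ∎

## C Some bounds for weighted lattice sums

**Proposition C.1.** *For $R\ge1$ and $0<\epsilon\le1$,*
$$
\mathcal W_\infty(R)\le C\,\mathcal R(R)\log(2R), \tag{C.1}
$$
$$
\mathcal W_\infty(R)\le\begin{cases}C_\epsilon R^{2+\epsilon},&p=4,\\ CR^{p-2},&p\ge5,\end{cases} \tag{C.2}
$$
$$
\mathcal W_2(R)\le\begin{cases}CR^{1/2},&p=2,\\ CR\sqrt{\log(2R)},&p=3,\\ CR^{p-2},&p\ge4.\end{cases} \tag{C.3}
$$

Bounds (C.2) and (C.3) adapt known arguments to smooth weights. For the mean square method, see e.g. Iosevich, Sawyer and Seeger (2002).

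*Proof.* We may assume $R\ge4$. Writing $W=(W+1)-1$, we may also assume $W\ge0$. Put $w=W(\cdot/R)$.

**Step 1. Fourier expansion.** Let $R/2\le r\le3R$ and $\|m\|\ge1/K$. The divergence theorem and stationary phase on the sphere (Hörmander, 1990, Section 7.7) give
$$
\widehat{w\mathbb 1_{\mathbb B_r}}(m)=\frac{r^{(p-1)/2}}{\|m\|^{(p+1)/2}}\Bigl\{c_p\,w\Bigl(\frac{rm}{\|m\|}\Bigr)e(-r\|m\|)+\overline{c_p}\,w\Bigl(-\frac{rm}{\|m\|}\Bigr)e(r\|m\|)+O\Bigl(\frac1{R\|m\|}\Bigr)\Bigr\} \tag{C.4}
$$
with a complex constant $c_p\ne0$. For $w\equiv1$, this holds for all $r\ge R/2$.

Let $\rho$ be a smooth even probability density supported in $\mathbb B_1$, and put $\rho_R=R^p\rho(R\,\cdot)$. The function $w\mathbb 1_{\mathbb B_r}$ lies between the two functions $(w\mathbb 1_{\mathbb B_{r\pm1/R}})*\rho_R$, up to an error $CR^{-2}\mathbb 1_{\mathbb B_r}$. The integrals of these three functions differ by $O(R^{p-2})$.

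Apply Poisson summation to the smoothed functions and use (C.4). The error terms add up to $O(R^{p-2})$, and the two main sums are complex conjugates. For $R\le r\le2R$, we obtain
$$
|\sigma(w\mathbb 1_{\mathbb B_r})|\le CR^{p-2}+CR^{(p-1)/2}\sum_\pm|\mathcal T(r\pm1/R)|, \tag{C.5}
$$
where
$$
\mathcal T(r)=\sum_{m\in\Lambda^*\setminus\{0\}}\hat\rho(m/R)\,w\Bigl(\frac{rm}{\|m\|}\Bigr)\frac{e(\langle a,m\rangle-r\|m\|)}{\|m\|^{(p+1)/2}} .
$$

**Step 2. Proof of (C.1).** For $r\le CR$, regard $\sigma(\mathbb 1_{\mathbb B_r})$ as a periodic function of $a$. By Lemma A.1(i), it is bounded by $C\mathcal R(R)$. Its Fourier coefficients are $\hat{\mathbb 1}_{\mathbb B_r}(m)$ for $m\ne0$.

Let $b$ be supported in $\{1/2\le\|x\|\le2\}$, and let $M\ge1/(2K)$. Multiplying the coefficients by $b(m/M)$ amounts to convolution with a kernel of $L^1$ norm at most $C\|b\|_{C^{p+1}}$. Hence
$$
\Bigl|\sum_mb(m/M)\,\hat{\mathbb 1}_{\mathbb B_r}(m)\,e(\langle a,m\rangle)\Bigr|\le C\|b\|_{C^{p+1}}\mathcal R(R). \tag{C.6}
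$$

We separate the two phases in (C.4) by using two radii. Put $U_r=r^{-(p-1)/2}\hat{\mathbb 1}_{\mathbb B_r}$ and $h=1/(8M)$. Then
$$
e(h\|m\|)U_r(m)-U_{r+h}(m)=\frac{2ic_p\sin(2\pi h\|m\|)\,e(-r\|m\|)+O\bigl(1/(R\|m\|)\bigr)}{\|m\|^{(p+1)/2}} .
$$
On the support of $b(\cdot/M)$, the argument of the sine lies in $[\pi/8,\pi/2]$. So the reciprocal of the sine and the factor $e(h\|m\|)$ are fixed smooth functions of $m/M$, and they can be absorbed into $b$. Applying (C.6) at the radii $r$ and $r+h$ gives, for $R/2\le r\le3R$,
$$
R^{(p-1)/2}\Bigl|\sum_mb(m/M)\frac{e(\langle a,m\rangle-r\|m\|)}{\|m\|^{(p+1)/2}}\Bigr|\le C\|b\|_{C^{p+1}}\bigl\{\mathcal R(R)+(RM)^{(p-3)/2}\bigr\}.
$$

A smooth dyadic partition of unity splits $\mathcal T(r)$ into sums of this form with $\|b\|_{C^{p+1}}\le C(1+M/R)^{-p}$. Also,
$$
(RM)^{(p-3)/2}\le CR^{p-2}(1+M/R)^{p-1}.
$$
Summing over dyadic $M$ and using (C.5) and Lemma A.1(ii) proves (C.1).

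**Step 3. Proof of (C.3).** Integrate $|\mathcal T(r)|^2$ against a smooth cutoff in $r/R$ supported in $[1/2,3]$. Expand the square and integrate by parts twice. With $c_m=\|m\|^{-(p+1)/2}(1+\|m\|/R)^{-p}$,
$$
\frac1R\int_{3R/4}^{9R/4}|\mathcal T|^2\,dr\le C\sum_{m,m'}\frac{c_mc_{m'}}{\bigl(1+R\,\bigl|\|m\|-\|m'\|\bigr|\bigr)^2}\le C\sum_{|\|m\|-\|m'\||\le1/R}c_mc_{m'} . \tag{C.7}
$$
For the last inequality, group the points by the integer part of $R\|m\|$ and apply the Cauchy–Schwarz inequality.

For $M\ge1$, any pair in the last sum that lies in $\mathbb B_M$ satisfies $|\|m\|^2-\|m'\|^2|\le H\stackrel{\rm def}{=}1+2M/R$. Majorize the indicator of $[-H,H]$ by a Fejér kernel. The number of such pairs is then at most
$$
CH\int_{-1}^1\Bigl|\sum_{m\in\Lambda^*}\chi(m/M)\,e(t\|m\|^2)\Bigr|^2dt .
$$
By (B.2), this is at most $CHM^{2p-2}$ for $p\ge3$ (take $\beta=1$) and at most $CHM^{5/2}$ for $p=2$ (take $\beta=5/4$).

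Now sum over the dyadic ranges $\|m\|\asymp\|m'\|\asymp M$. For $p=2$, the right side of (C.7) is at most $C\sum_MM^{-1/2}\le C$. For $p\ge3$, it is at most
$$
C\sum_MM^{p-3}(1+M/R)^{1-2p}.
$$
This is $O(\log R)$ for $p=3$ and $O(R^{p-3})$ for $p\ge4$. Together with (C.5), these bounds prove (C.3).

**Step 4. Proof of (C.2).** Let $p\ge4$. Replace $W$ by $W\chi$, which changes nothing for $r\le2R$. Let $\Theta$ be as in Lemma B.2, and put $\Theta_0(t)=\int w(x)e(t\|x\|^2)\,dx$.

The indicator of $[-r^2,r^2]$ has a majorant and a minorant, each at $L^1$ distance $1$ from it, whose Fourier transforms are supported in $[-1,1]$. These are Selberg's functions; see Vaaler (1985). The image of the measure $w\,dx$ under $x\mapsto\|x\|^2$ has density at most $CR^{p-2}$. Therefore
$$
|\sigma(w\mathbb 1_{\mathbb B_r})|\le CR^{p-2}+C\int_{-1}^1|\Theta(t)-\Theta_0(t)|\,\min(R^2,|t|^{-1})\,dt .
$$

Put $t_1=1/(12KR)$. For $|t|\le t_1$, $x\in\mathbb B_{3R}$ and $m\in\Lambda^*\setminus\{0\}$, we have $\|2tx-m\|\ge\|m\|/2$. Poisson summation and $k_0$ integrations by parts give $|\Theta-\Theta_0|\le CR^{p-k_0}$. This range contributes $O(1)$.

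On the remaining range, the Fresnel formula gives $|\Theta_0(t)|\le C|t|^{-p/2}\|\hat W\|_1$. This contributes at most $CR^{p/2}\le CR^{p-2}$. Finally, let $\beta\ge1/2$ with $\beta p>2$. Summing the second bound of (B.2) over dyadic $T$ yields
$$
\int_{t_1\le|t|\le1}|\Theta(t)|\frac{dt}{|t|}\le CR^{p/2}\sum_T(RT)^{\beta p-2}\le CR^{p/2+\beta p-2}.
$$
Take $\beta=1/2$ if $p\ge5$, and $\beta=1/2+\epsilon/4$ if $p=4$. ∎

## References

Assylbekov, Zh. A., Zubov, V. N. and Ulyanov, V. V. (2011). On approximating some statistics of goodness-of-fit tests in the case of three-dimensional discrete data. *Siberian Math. J.* 52, 571–584.

Benjamini, I., Duminil-Copin, H., Kozma, G. and Yadin, A. (2015). Disorder, entropy and harmonic functions. *Ann. Probab.* 43, 2332–2373.

Bentkus, V. and Götze, F. (1997). Uniform rates of convergence in the CLT for quadratic forms in multidimensional spaces. *Probab. Theory Related Fields* 109, 367–416.

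Buterus, P., Götze, F., Hille, T. and Margulis, G. (2022). Distribution of values of quadratic forms at integral points. *Invent. Math.* 227, 857–961.

Cramér, H. (1922). Über zwei Sätze des Herrn G. H. Hardy. *Math. Z.* 15, 201–210.

Esseen, C.-G. (1945). Fourier analysis of distribution functions. *Acta Math.* 77, 1–125.

Fang, X. and Koike, Y. (2024). Large-dimensional central limit theorem with fourth-moment error bounds on convex sets and balls. *Ann. Appl. Probab.* 34. arXiv:2009.00339.

Fang, X., Liu, S.-H. and Shao, Q.-M. (2023). Cramér-type moderate deviation for quadratic forms with a fast rate. *Bernoulli* 29. arXiv:2111.00679.

Götze, F. (2004). Lattice point problems and values of quadratic forms. *Invent. Math.* 157, 195–226.

Götze, F. and Zaitsev, A. Yu. (2014). Explicit rates of approximation in the CLT for quadratic forms. *Ann. Probab.* 42, 354–397.

Guo, J. (2012). On lattice points in large convex bodies. *Acta Arith.* 151, 83–108.

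Hörmander, L. (1990). *The Analysis of Linear Partial Differential Operators I*, 2nd ed. Springer.

Huxley, M. N. (2003). Exponential sums and lattice points III. *Proc. London Math. Soc.* 87, 591–609.

Iosevich, A., Sawyer, E. and Seeger, A. (2002). Mean square discrepancy bounds for the number of lattice points in large convex bodies. *J. Anal. Math.* 87, 209–230.

Jarník, V. (1940). Über die Mittelwertsätze der Gitterpunktlehre V. *Časopis Pěst. Mat. Fys.* 69, 148–174.

Laurent, B. and Massart, P. (2000). Adaptive estimation of a quadratic functional by model selection. *Ann. Statist.* 28, 1302–1338.

Mattner, L. and Roos, B. (2007). A shorter proof of Kanter's Bessel function concentration bound. *Probab. Theory Related Fields* 139, 191–205.

Naumov, A., Samsonov, S., Spokoiny, V. and Ulyanov, V. (2026). Effective-dimension bounds in the central limit theorem for centered Euclidean balls. arXiv:2610.12722.

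Röllin, A. and Ross, N. (2015). Local limit theorems via Landau–Kolmogorov inequalities. *Bernoulli* 21, 851–880.

Spokoiny, V. (2023). Concentration of a high dimensional sub-gaussian vector. arXiv preprint.

Vaaler, J. D. (1985). Some extremal functions in Fourier analysis. *Bull. Amer. Math. Soc.* 12, 183–216.

Yarnold, J. K. (1972). Asymptotic approximations for the probability that a sum of lattice random vectors lies in a convex set. *Ann. Math. Statist.* 43, 1566–1580.
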